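\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{cor}{Corollary}
\newtheorem{prop}{Proposition}
\newtheorem{definition}{Definition}
\newtheorem{example}{Example}

\newcommand{\R}{\mathbb{R}}
\newcommand{\HH}{\mathbb{H}\mathrm{H}}
\newcommand{\OH}{\mathbb{O}\mathrm{H}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fk}{\mathfrak{k}}
\newcommand{\fp}{\mathfrak{p}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\ad}{ad}

\begin{document}

\title[Stable minimal hypersurfaces in locally symmetric spaces]{A Simons' type formula in locally symmetric spaces and nonexistence of stable minimal hypersurfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that, in a locally symmetric space, the ambient curvature terms of Simons' equation differ by a divergence from a function of the unit normal. As an application, compact quotients of the quaternionic hyperbolic spaces of real dimension at least $12$, of the Cayley hyperbolic plane, and of irreducible symmetric spaces of noncompact type and rank at least four contain no closed two-sided stable minimal hypersurface. In these manifolds any two minimal hypersurfaces intersect, and the area of each one is bounded below linearly in the ambient volume.
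\end{abstract}

\maketitle

\section{Introduction}\label{introduction}

Simons \cite{S} observed that positive Ricci curvature rules out closed two-sided stable minimal hypersurfaces. Under the same assumption, Frankel \cite{Fr} proved that any two closed minimal hypersurfaces meet, a property later used by Marques-Neves \cite{MN} in min-max theory. Negative curvature works in the opposite direction, since it contributes positively to the second variation of area. Every closed hyperbolic $3$-manifold contains immersed two-sided stable minimal surfaces, by Kahn-Markovic \cite{KM} and Schoen-Yau \cite{SY}. In all dimensions there are closed real and complex hyperbolic manifolds with positive first Betti number (\cite{Mi}, \cite{Ka2}), and in them such hypersurfaces arise by minimizing in a homology class.

This leads to the following problem: \emph{does every closed manifold of negative sectional curvature contain a closed two-sided stable minimal hypersurface, if self-intersections and the usual small singular set are allowed?} To our knowledge it has been open. Topology cannot give a negative answer. Property (T) (\cite{Ka1}, \cite{Ko}) forces the first Betti number to vanish, but it does not exclude local minima of area, and every manifold has metrics with stable minimal spheres.

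In this paper we answer the question in the negative. The method resembles a computation of Cheng-Mejia-Zhou \cite{CMZ}. They wrote Simons' equation for $f$-minimal hypersurfaces in a weighted manifold. In the cylinder $\mathbb{S}^n\times\R$ they found that its ambient curvature terms, which are quadratic in the second fundamental form $A$, integrate to an expression in the unit normal alone, and they deduced a pinching theorem. We prove such a reduction in every locally symmetric space (Proposition \ref{prop-div}). In noncompact type it bounds the mean of $|A|^2$ from below, and the bound can exceed what stability allows.

We call an irreducible symmetric space $X=G/K$ of noncompact type \emph{admissible} if it is one of the following:
\begin{enumerate}
\item[(a)] the quaternionic hyperbolic space $\HH^m$, $m\geq 3$;
\item[(b)] the Cayley hyperbolic plane $\OH^2$;
\item[(c)] a space of rank at least two for which the Lie algebra $\fg$ of $G$ is not isomorphic to one of
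\begin{equation}\label{list}
\begin{gathered}
\mathfrak{sl}(3,\R),\quad \mathfrak{sl}(4,\R),\quad \mathfrak{sl}(3,\mathbb{C}),\quad \mathfrak{so}(5,\mathbb{C}),\quad \mathfrak{sp}(3,\R),\\
\fg_{2(2)},\quad \mathfrak{su}(2,3),\quad \mathfrak{su}(2,4),\quad \mathfrak{so}(2,q).
\end{gathered}
\end{equation}
\end{enumerate}
In particular, all irreducible spaces of rank at least four are admissible.

\begin{theorem}\label{thm-stable}
Let $X$ be admissible and let $M$ be locally isometric to $X$. There is $\varepsilon=\varepsilon(X)>0$ such that every two-sided stable minimal hypersurface $\Sigma$ immersed in $M$ satisfies
\begin{equation}\label{gap}
\int_\Sigma|\nabla u|^2\geq\varepsilon\int_\Sigma u^2\qquad\text{for all } u\in C_c^\infty(\Sigma).
\end{equation}
Consequently, no two-sided stable minimal hypersurface in $M$ is closed, or closed up to a small singular set in the sense of Definition \ref{def-sing}.
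\end{theorem}

Since $X$ has compact quotients \cite{Bo}, cases (a) and (b) settle the problem above.

\begin{cor}\label{cor-neg}
In every dimension $4m\geq 12$ there are closed manifolds with sectional curvature in $[-1,-\frac14]$ that contain no two-sided stable minimal hypersurface which is closed, or closed up to a small singular set.
\end{cor}

Our second application concerns all minimal hypersurfaces, stable or not, and needs no regularity.

\begin{theorem}\label{thm-area}
Let $M^{n+1}$ be a closed connected manifold locally isometric to an admissible space $X$. Then
\begin{enumerate}
\item[(i)] the supports of any two nonzero stationary $n$-varifolds in $M$ intersect;
\item[(ii)] every nonzero stationary integral $n$-varifold in $M$ has mass at least $c(X)\operatorname{Vol}(M)$, where $c(X)>0$ depends only on $X$.
\end{enumerate}
\end{theorem}

Fr\c{a}czyk-Lowe \cite{FL} obtained linear volume bounds for minimal submanifolds of low codimension in compact quotients of $\OH^2$, by comparing volume growth with the decay of matrix coefficients. So we claim no novelty for (ii) in case (b).

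Theorem \ref{thm-stable} is a hypersurface analogue of Matsushima's vanishing theorem for harmonic $1$-forms \cite{Ma} and of its extensions by Corlette \cite{Co} and Mok-Siu-Yeung \cite{MSY}. The idea of pairing a Ricci identity with a parallel curvature tensor is Matsushima's. In our argument stability takes the place of the Bochner formula. For complex space forms, our identity amounts to Yano's integral formula \cite{Y} for the vector field $J\nu$.

By the examples mentioned at the beginning, Theorem \ref{thm-stable} fails for real and complex hyperbolic spaces. For $\HH^2$ and for the spaces in \eqref{list} our estimate is too weak, and these cases remain open.

The paper proceeds as follows. Section \ref{notation} fixes the notation. Section \ref{formula} contains the Simons' type formula and the resulting lower bound for $|A|^2$. Theorem \ref{thm-stable} is proved in Section \ref{sec-stable} and Theorem \ref{thm-area} in Section \ref{sec-area}.

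\section{Definitions and notation}\label{notation}

Let $(M^{n+1},\bar g)$ be a Riemannian manifold with connection $\overline\nabla$ and curvature tensor $\bar R$. Our convention is that $\bar R(v,w,v,w)$ is the sectional curvature for orthonormal $v,w$. We put $T=-\bar R$. For a unit vector $\nu$, let $T_\nu$ be the symmetric endomorphism given by $\langle T_\nu v,w\rangle=T(\nu,v,\nu,w)$.

Let $\Sigma^n$ be an immersed hypersurface with local unit normal $\nu$ and local orthonormal frame $e_1,\dots,e_n$. We set $Av=\overline\nabla_v\nu$, $a_{ij}=\langle Ae_i,e_j\rangle$, $H=\tr A$ and $a_{ij,k}=(\nabla_{e_k}A)(e_i,e_j)$. The indices $i,j,k,l$ run from $1$ to $n$, and a subscript $\nu$ stands for the normal. The Codazzi equation reads
\begin{equation}\label{codazzi}
a_{jk,i}-a_{ik,j}=T_{ij\nu k}.
\end{equation}
We write $\|\cdot\|$ for the $L^2$ norm on $\Sigma$.

\begin{definition}
A two-sided minimal hypersurface $\Sigma$ is stable if
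\begin{equation}\label{stab}
\int_\Sigma\big(|A|^2+\overline{\mathrm{Ric}}(\nu,\nu)\big)u^2\leq\int_\Sigma|\nabla u|^2\qquad\text{for all }u\in C_c^\infty(\Sigma).
\end{equation}
\end{definition}

\begin{definition}\label{def-sing}
A smooth embedded hypersurface $\Sigma$ is closed up to a small singular set if $\overline\Sigma$ is compact, $\mathcal H^{n-2}(\overline\Sigma\setminus\Sigma)=0$, and $\mathcal H^n(\Sigma\cap B_r)\leq Cr^n$ for some $C$ and all balls $B_r$.
\end{definition}

In a closed manifold this includes the hypersurfaces produced by min-max theory \cite{SS}. It also includes the regular part of the boundary of an isoperimetric region, or of a local minimizer of perimeter plus the integral of a smooth function. These boundaries have singular sets of dimension at most $n-7$ (\cite{Mag}, \cite{Mo}).

Cover the singular set by finitely many balls with $\sum r_i^{n-2}$ small, and take the minimum of the usual cutoff functions of these balls. After smoothing, this gives $\eta_j\in C_c^\infty(\Sigma)$ with
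\begin{equation}\label{cutoff}
0\leq\eta_j\leq1,\qquad \eta_j\to1\ \text{ pointwise},\qquad \|\nabla\eta_j\|\to0 .
\end{equation}
If $\Sigma$ is closed we take $\eta_j=1$.

Now let $X=G/K$ be an irreducible symmetric space of noncompact type and dimension $n+1$, with Cartan decomposition $\fg=\fk\oplus\fp$ and Killing form $B$. We refer to \cite{He} for the standard facts below. \emph{We scale the metric so that the minimum of the sectional curvature is $-1$.} Write $\overline{\mathrm{Ric}}=-\rho\,\bar g$. The metric on $\fp$ is $B/2\rho$, and we give $\fk$ the metric $-B/2\rho$. Then
\begin{equation}\label{bracket}
T(v,w,v',w')=\langle[v,w],[v',w']\rangle .
\end{equation}
If $\nu$ lies in a maximal abelian subspace of $\fp$, then $T_\nu$ has the eigenvalues $\alpha(\nu)^2$ with multiplicities $m_\alpha$, where $\alpha$ runs over the positive restricted roots, and its other eigenvalues are zero. The longest restricted root has length one, and
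\begin{equation}\label{roots}
\rho=\sum m_\alpha\,\alpha(\nu)^2,\qquad |T_\nu|^2=\sum m_\alpha\,\alpha(\nu)^4 .
\end{equation}

Let $\mathcal T$ be the operator on $\Lambda^2\fp$ defined by $T$. By irreducibility, the number $\frac12|T(\cdot,\cdot,\nu,\cdot)|^2$ is the same for all unit vectors $\nu\in\fp$. Summing over an orthonormal basis, we see that it equals
\begin{equation}\label{Gamma}
\Gamma:=\frac{2}{n+1}\tr\mathcal T^2 .
\end{equation}
Let $-\kappa$ be the maximum of the sectional curvature. Thus $\kappa=\frac14$ for $\HH^m$ and $\OH^2$, and $\kappa=0$ in higher rank. When $X$ is not real hyperbolic, we define
\begin{equation}\label{beta}
\tau=\max_{|\nu|=1}|T_\nu|,\qquad \beta=\frac{\Gamma-\tau^2}{1-\kappa}.
\end{equation}

\section{Simons' type formula in locally symmetric spaces}\label{formula}

On a hypersurface $\Sigma\subset M$ consider the function
\begin{equation}\label{Q}
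Q=\sum_{i,j,k,l}T_{ijlk}\,a_{il}a_{jk}+\tr(T_\nu A^2).
\end{equation}
If $M$ is locally symmetric with $\overline{\mathrm{Ric}}=-\rho\bar g$ and $\Sigma$ is minimal, then Simons' equation, in the form given in \cite[Section 3]{CMZ}, is
\[
\tfrac12\Delta|A|^2=|\nabla A|^2-\rho|A|^2-|A|^4+2Q .
\]
We first compute $Q$ up to a divergence.

\begin{prop}\label{prop-div}
Let $\Sigma$ be any hypersurface immersed in a locally symmetric space. Let $Y$ be the tangent vector field with components $Y_i=\sum_{j,k}T_{ij\nu k}a_{jk}$. Then
\begin{equation}\label{div}
\dv Y=Q+\frac12\sum_{i,j,k}T_{ij\nu k}^2-H\tr(T_\nu A).
\end{equation}
\end{prop}

\begin{proof}
The field $Y$ does not depend on the sign of $\nu$, so it is globally defined. Fix $p\in\Sigma$ and choose the frame so that $\nabla_{e_i}e_j=0$ at $p$. Then $\overline\nabla_{e_i}e_j=-a_{ij}\nu$ at $p$. Since $\overline\nabla T=0$ and $T_{ij\nu\nu}=0$, we have at $p$
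\[
e_i(T_{ij\nu k})=-a_{ii}T_{\nu j\nu k}-a_{ij}T_{i\nu\nu k}+\sum_l a_{il}T_{ijlk}.
\]
Multiplying by $a_{jk}$, summing and using $T_{i\nu\nu k}=-T_{\nu i\nu k}$, we get
\begin{equation}\label{part1}
\sum_{i,j,k}e_i(T_{ij\nu k})\,a_{jk}=-H\tr(T_\nu A)+Q .
\end{equation}
On the other hand, $T_{ij\nu k}$ is skew in $i,j$. So \eqref{codazzi} gives
\begin{equation}\label{part2}
\sum_{i,j,k}T_{ij\nu k}\,a_{jk,i}=\frac12\sum_{i,j,k}T_{ij\nu k}(a_{jk,i}-a_{ik,j})=\frac12\sum_{i,j,k}T_{ij\nu k}^2 .
\end{equation}
The sum of \eqref{part1} and \eqref{part2} is \eqref{div}.
\end{proof}

\begin{example}
In $\mathbb S^n(\sqrt{2(n-1)})\times\R$, put $\theta=\langle\nu,\partial_t\rangle$. Then $\sum T_{ij\nu k}^2=\frac{1}{2(n-1)}\theta^2(1-\theta^2)$. This is the term to which the curvature terms are reduced in \cite[Section 5]{CMZ}.
\end{example}

Suppose from now on that $M$ is locally isometric to $X$. In the full norm $|T(\cdot,\cdot,\nu,\cdot)|^2=2\Gamma$, the components with a second normal index contribute $2|T_\nu|^2$. Hence
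\begin{equation}\label{defect}
\frac12\sum_{i,j,k}T_{ij\nu k}^2=\Gamma-|T_\nu|^2\geq(1-\kappa)\beta,\qquad |Y|\leq\sqrt{2\Gamma}\,|A| .
\end{equation}

Next we bound $Q$ from below. The eigenvalues of the quadratic form involved are classical (see \cite{KN}); we include a short proof of the estimate we need.

\begin{lemma}\label{lem-Q}
$Q\geq-(1-\kappa)|A|^2$.
\end{lemma}

\begin{proof}
Since $T_\nu\geq\kappa$ on $\nu^\perp$, it suffices to show that the first term of \eqref{Q} is at least $-|A|^2$. Let $\{Z_s\}$ be an orthonormal basis of $\fk$ containing a basis of a Cartan subalgebra $\mathfrak t$ of $\fk$. Put $J_s=\ad Z_s|_\fp$. By \eqref{bracket},
\[
T(v,w,v',w')=\sum_s\langle J_sv,w\rangle\langle J_sv',w'\rangle .
\]
Regard $A$ as an element of $\fp\otimes\fp$. Then the first term of \eqref{Q} is $\langle SA,A\rangle$, where $S=\sum_sJ_s\otimes J_s$.

The Casimir operator $-\sum Z_s^2$ acts on the irreducible $\fk$-module $V_\lambda$ of highest weight $\lambda$ by $c_\lambda=|\lambda+\delta|^2-|\delta|^2$, where $\delta$ is half the sum of the positive roots of $\fk$. Let $V_\lambda,V_{\lambda'}\subset\fp\otimes\mathbb C$ and $V_\mu\subset V_\lambda\otimes V_{\lambda'}$. Then $c_\mu\leq c_{\lambda+\lambda'}$. So on $V_\mu$,
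\[
2S=c_\lambda+c_{\lambda'}-c_\mu\geq c_\lambda+c_{\lambda'}-c_{\lambda+\lambda'}=-2\langle\lambda,\lambda'\rangle .
\]
A nonzero weight $\lambda$ of $\fp\otimes\mathbb C$ has a weight vector $v+\sqrt{-1}\,w$ with $v,w\in\fp$ orthonormal, and
\[
|\lambda|^2=\sum_{Z_s\in\mathfrak t}\langle J_sv,w\rangle^2\leq T(v,w,v,w)\leq1 .
\]
Therefore $S\geq-1$.
\end{proof}

\begin{prop}\label{prop-int}
Let $\Sigma$ be a hypersurface immersed in $M$ with $|H|\leq c$. Then for all $u\in C_c^\infty(\Sigma)$,
\begin{equation}\label{main}
(1-\kappa)\beta\|u\|^2\leq(1-\kappa)\|uA\|^2+\Big(c\tau\|u\|+2\sqrt{2\Gamma}\,\|\nabla u\|\Big)\|uA\| .
\end{equation}
\end{prop}

\begin{proof}
Multiply \eqref{div} by $u^2$ and integrate by parts. This gives
\[
\int_\Sigma u^2\big(\Gamma-|T_\nu|^2\big)=\int_\Sigma u^2\big(-Q+H\tr(T_\nu A)\big)-2\int_\Sigma u\langle\nabla u,Y\rangle .
\]
Now use \eqref{defect}, Lemma \ref{lem-Q}, the bound $|\tr(T_\nu A)|\leq\tau|A|$ and the Cauchy-Schwarz inequality.
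\end{proof}

Taking $u=1$ and $c=0$, we obtain

\begin{cor}\label{cor-mean}
Every closed minimal hypersurface immersed in $M$ satisfies $\int_\Sigma|A|^2\geq\beta\operatorname{Area}(\Sigma)$.
\end{cor}

\section{Instability of minimal hypersurfaces}\label{sec-stable}

A closed two-sided stable minimal hypersurface satisfies $\int_\Sigma|A|^2\leq\rho\operatorname{Area}(\Sigma)$. So we have to compare $\beta$ with $\rho$. We begin with two ways of evaluating $\Gamma$.

\begin{lemma}\label{lem-Gamma}
Write $\fk=\bigoplus\fk_s$ as the sum of its simple ideals and its center. Define $b_s$ by $B_{\fk}=b_sB$ on $\fk_s$, where $B_\fk$ is the Killing form of $\fk$. Then
\begin{equation}\label{exact}
\Gamma=\frac{2}{n+1}\sum_s\rho^2(1-b_s)^2\dim\fk_s .
\end{equation}
Moreover,
\begin{equation}\label{gamma}
\Gamma\geq\gamma\rho,\qquad\text{where }\ \gamma:=\frac{\rho\dim X}{2\dim\fk}.
\end{equation}
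\end{lemma}

\begin{proof}
By \eqref{bracket}, $\mathcal T=\pi^*\pi$, where $\pi:\Lambda^2\fp\to\fk$ is the bracket. The operator $\pi\pi^*$ has the same nonzero eigenvalues. It is $\fk$-equivariant, so it preserves each $\fk_s$. For $Z\in\fk_s$,
\[
|\pi^*Z|^2=\tfrac12\big|\ad Z|_\fp\big|^2=\tfrac12\big(B_\fk(Z,Z)-B(Z,Z)\big)=\rho(1-b_s)|Z|^2 .
\]
With \eqref{Gamma} this proves \eqref{exact}. Also $\tr\mathcal T=\frac12(n+1)\rho$, and $\mathcal T$ has rank at most $\dim\fk$. So \eqref{gamma} follows from the Cauchy-Schwarz inequality.
\end{proof}

\begin{prop}\label{prop-beta}
If $X$ is admissible, then $\beta>\rho$.
\end{prop}

\begin{proof}
\emph{Rank one.} For $\HH^m$, the operator $T_\nu$ on $\nu^\perp$ has the eigenvalue $1$ with multiplicity $3$ and the eigenvalue $\frac14$ with multiplicity $4(m-1)$. So $\rho=m+2$ and $\tau^2=3+\frac{m-1}4$. The ideals $\mathfrak{sp}(m)$ and $\mathfrak{sp}(1)$ have $b_s=\frac{m+1}{m+2}$ and $b_s=\frac2{m+2}$. By \eqref{exact},
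\[
\Gamma=\frac{m(2m+1)+3m^2}{2m}=\frac{5m+1}2,\qquad \beta=3(m-1).
\]
Thus $\beta>\rho$ exactly when $m\geq3$.

For $\OH^2$ the multiplicities are $7$ and $8$, so $\rho=9$ and $\tau^2=\frac{15}2$. Here $\fk=\mathfrak{so}(9)$ and $b_s=\frac79$. Hence $\Gamma=18$ and $\beta=14>9$.

\emph{Higher rank.} Now $\kappa=0$, and we must show that $\Gamma-\tau^2>\rho$. First note that $\tau^2<\rho$. Indeed, $\alpha(\nu)^2\leq1$ in \eqref{roots}. If $|T_\nu|^2=\rho$, then every root is either $\pm\nu$ or orthogonal to $\nu$. This is impossible in an irreducible root system of rank at least two. So by \eqref{gamma}, \emph{we are done whenever $\gamma\geq2$.}

The restricted roots and multiplicities in \cite[Chapter X]{He} give the following values. Here $p\leq q$, and $h$ denotes the dual Coxeter number.
\[
\renewcommand{\arraystretch}{1.3}
\begin{array}{l|c|c|c|c}
\fg&\dim X&\dim\fk&\rho&\gamma\\ \hline
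\text{complex}&\dim_{\mathbb C}\fg&\dim_{\mathbb C}\fg&h&h/2\\
\mathfrak{sl}(k,\R)&\frac{(k-1)(k+2)}2&\frac{k(k-1)}2&\frac k2&\frac{k+2}4\\
\mathfrak{sl}(k,\mathbb H)&(k-1)(2k+1)&k(2k+1)&2k&k-1\\
\mathfrak{so}(p,q)&pq&\frac{p^2+q^2-p-q}2&\frac{p+q-2}2&\geq p/2\\
\mathfrak{su}(p,q)&2pq&p^2+q^2-1&\frac{p+q}2&>p/2\\
\mathfrak{sp}(p,q)&4pq&2p^2+2q^2+p+q&p+q+1&\geq p\\
\mathfrak{sp}(k,\R)&k(k+1)&k^2&\frac{k+1}2&\frac{(k+1)^2}{4k}\\
\mathfrak{so}^*(2k)&k(k-1)&k^2&k-1&\frac{(k-1)^2}{2k}
\end{array}
\]
For $\mathfrak{so}(p,q)$ the inequality is strict when $2\leq p<q$. For the exceptional spaces EI, \dots, EIX and FI, the triples $(\dim X,\dim\fk,\rho)$ are
\begin{gather*}
(42,36,6),\ (40,38,6),\ (32,46,6),\ (26,52,12),\ (70,63,9),\\
(64,69,9),\ (54,79,9),\ (128,120,15),\ (112,136,15),\ (28,24,\tfrac92),
\end{gather*}
and $\gamma>2$ in each case.

Recall the isomorphisms $\mathfrak{so}(3,3)\cong\mathfrak{sl}(4,\R)$, $\mathfrak{su}(2,2)\cong\mathfrak{so}(2,4)$, $\mathfrak{sp}(2,\R)\cong\mathfrak{so}(2,3)$ and $\mathfrak{so}^*(8)\cong\mathfrak{so}(2,6)$. Then every admissible algebra with $\gamma<2$ is among those treated in the three cases below. We write $\nu=(\nu_i)$ in standard orthonormal coordinates and put $\sigma=\sum\nu_i^4\leq1$.

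\emph{Case 1:} $\mathfrak{sl}(5,\R)$. The roots are $(\nu_i-\nu_j)/\sqrt2$, with $\sum\nu_i=0$. So $|T_\nu|^2=\frac14(5\sigma+3)$. As $\sigma\leq\max\nu_i^2\leq\frac45$, we get
\[
\Gamma-\tau^2\geq\tfrac{35}8-\tfrac74>\tfrac52=\rho .
\]

\emph{Case 2:} $\mathfrak{so}(3,q)$, $q\geq4$. The roots are $(\nu_i\pm\nu_j)/\sqrt2$ and $\nu_i/\sqrt2$, with multiplicities $1$ and $q-3$. So $|T_\nu|^2=\frac14\big(6+(q-5)\sigma\big)$. If $q\geq5$, then $\tau^2\leq\rho/2$ and $\gamma>\frac32$, which suffices. If $q=4$, then $\gamma=\frac53$ and
\[
\Gamma-\tau^2\geq\tfrac{25}6-\tfrac32>\tfrac52=\rho .
\]

\emph{Case 3:} $\mathfrak{su}(3,q)$ with $q\geq3$, $\mathfrak{sp}(4,\R)$, $\mathfrak{sp}(5,\R)$, $\mathfrak{so}^*(10)$, and $\mathfrak{su}(2,q)$ with $q\geq5$. Let $r$ be the rank. The roots are $\frac12(\nu_i\pm\nu_j)$, $\frac12\nu_i$ and $\nu_i$, with multiplicities $m_1$, $m_2$ and $1$. The pair $(m_1,m_2)$ is $(2,2q-2p)$ for $\mathfrak{su}(p,q)$, $(1,0)$ for $\mathfrak{sp}(k,\R)$ and $(4,4)$ for $\mathfrak{so}^*(10)$. We have
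\[
|T_\nu|^2=\tfrac1{16}\Big(6m_1+\big(2m_1(r-4)+m_2+16\big)\sigma\Big).
\]
The coefficient of $\sigma$ is positive. So the maximum is attained at $\sigma=1$, and $\tau^2=(\rho+3)/4$. By \eqref{gamma} it is enough to check that $\gamma>\frac54+\frac3{4\rho}$.

For $\mathfrak{su}(3,q)$ this holds because $\gamma>\frac32$ and $\rho\geq3$. For the next three algebras it reads $\frac{25}{16}>\frac{31}{20}$, $\frac95>\frac32$ and $\frac85>\frac{23}{16}$.

For $\mathfrak{su}(2,q)$ we use \eqref{exact} instead. The ideals $\mathfrak{su}(q)$, $\mathfrak{su}(2)$ and $\R$ have $b_s=\frac q{q+2}$, $\frac2{q+2}$ and $0$. Hence $\Gamma=q+\frac12$, and $\Gamma-\tau^2-\rho=\frac38(q-4)>0$.
\end{proof}

\noindent{\it Proof of Theorem \ref{thm-stable}.} Let $u\in C_c^\infty(\Sigma)$ with $\|u\|=1$, and put $x=\|\nabla u\|$. By \eqref{stab}, $\|uA\|^2\leq\rho+x^2$. So \eqref{main} with $c=0$ yields
\[
(1-\kappa)(\beta-\rho)\leq(1-\kappa)x^2+2\sqrt{2\Gamma}\,x\sqrt{\rho+x^2}.
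\]
The left side is positive by Proposition \ref{prop-beta}. Hence $x^2\geq\varepsilon$ for some $\varepsilon=\varepsilon(X)>0$, which is \eqref{gap}. If $\Sigma$ is closed, or closed up to a small singular set, the functions in \eqref{cutoff} violate \eqref{gap}. \qed

\section{Intersection and area theorem}\label{sec-area}

In this section $X$ is admissible, and $M$ is closed, connected and locally isometric to $X$. We write $|E|$ and $P(E)$ for the volume and perimeter of $E\subset M$, and $V=|M|$. Since $\beta>\rho$, there is a unique $c_0=c_0(X)>0$ with
\[
(1-\kappa)(\rho+c_0^2)+c_0\tau\sqrt{\rho+c_0^2}=(1-\kappa)\beta .
\]
Let $\Sigma$ be closed up to a small singular set, with $|H|\leq c_0$. Applying \eqref{main} to the functions in \eqref{cutoff}, we get
\begin{equation}\label{liminf}
\liminf_{j\to\infty}\int_\Sigma\big(|A|^2-\rho\big)\eta_j^2\geq c_0^2\operatorname{Area}(\Sigma).
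\end{equation}

We draw two consequences from \eqref{liminf}. The first is an isoperimetric inequality. With some constant, it also follows from property (T) and Buser's inequality \cite{Bu}. The comparison argument below goes back to Bavard-Pansu \cite{BP}.

\begin{lemma}\label{lem-iso}
Every set $E\subset M$ of finite perimeter satisfies
\[
P(E)\geq c_0|E|\big(1-|E|/V\big).
\]
\end{lemma}

\begin{proof}
Let $I$ be the isoperimetric profile of $M$ and $\phi(v)=c_0v(1-v/V)$. Suppose that the lower semicontinuous function $I-\phi$ has a negative minimum, at $v_0\in(0,V)$. Let $\Sigma$ be the regular part of the boundary of an isoperimetric region of volume $v_0$. Its mean curvature $H$ is constant.

Deform the region with normal speed $\eta_j$, and let $p_j(v)$ be its perimeter as a function of its volume. Then $p_j-\phi$ has a local minimum at $v_0$. So $H=p_j'(v_0)=\phi'(v_0)$, which gives $|H|\leq c_0$. Moreover,
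\[
-\frac{2c_0}V\leq p_j''(v_0)=\Big(\int_\Sigma\eta_j\Big)^{-2}\int_\Sigma\Big(|\nabla\eta_j|^2-(|A|^2-\rho)\eta_j^2\Big).
\]
By \eqref{liminf}, the upper limit of the right side is at most $-c_0^2/I(v_0)$. Since $I(v_0)<\phi(v_0)\leq c_0V/4$, this is less than $-4c_0/V$, a contradiction.
\end{proof}

The second concerns prescribed mean curvature functionals, which we use in the manner of Gromov's $\mu$-bubbles \cite{Gr}.

\begin{lemma}\label{lem-bubble}
Let $h\in C^\infty(M)$ satisfy $|h|\leq c_0$ and $|\overline\nabla h|<c_0^2$. Then no set $E$ with $0<|E|<V$ minimizes $P(E)+\int_Eh$ under all changes of small volume in a neighborhood of $\partial E$.
\end{lemma}

\begin{proof}
Otherwise the regular part $\Sigma$ of $\partial E$ is nonempty, is closed up to a small singular set, and has $H=-h$. The second variation formula gives
\[
\int_\Sigma\big(|A|^2-\rho-\partial_\nu h\big)\eta_j^2\leq\int_\Sigma|\nabla\eta_j|^2 .
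\]
Letting $j\to\infty$ contradicts \eqref{liminf}.
\end{proof}

Next we show that a stationary varifold is almost a barrier. We use the maximum principle of White \cite{W} in the following form. Suppose that a smooth function $g$, restricted to the support of a stationary $n$-varifold, has a local maximum at $p$, and that $\overline\nabla g(p)\neq0$. Then the trace of $\overline\nabla^2g$ on $\overline\nabla g(p)^\perp$ is nonpositive.

\begin{lemma}\label{lem-cut}
Let $d$ be the distance to the support $\mathcal S$ of a nonzero stationary $n$-varifold. Let $E\subset\{d\geq s\}$ have finite perimeter, where $s>0$. Put $E_t=E\cap\{d>t\}$. Then for all $t>0$,
\begin{equation}\label{cut}
P(E_t)\leq P(E)+\rho t\,|E\setminus E_t| .
\end{equation}
\end{lemma}

\begin{proof}
We first prove that
\begin{equation}\label{lap-d}
\overline\Delta d\leq\rho\,d\qquad\text{on }\{d>0\}
\end{equation}
in the sense of distributions. Since $d$ is locally semiconcave there, it is enough to show that $\overline\Delta\psi(x)\leq\rho r$ whenever a smooth $\psi$ touches $d$ from below at a point $x$ with $d(x)=r>0$.

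Let $\xi$ be a unit speed geodesic with $\xi(0)=p\in\mathcal S$ and $\xi(r)=x$. Then $\overline\nabla\psi(x)=\xi'(r)$. Since $\psi(\xi(t))\leq t$ near $t=r$, we also have $\overline\nabla^2\psi(\xi',\xi')\leq0$ at $x$.

For $v\in T_pM$, let $v(t)$ be its parallel transport along $\xi$. Let $\ell(v)$ be the length of the curve $t\mapsto\exp_{\xi(t)}v(t)$, $0\leq t\leq r$. The variation formulas for length give
\[
\ell(v)=r+\frac12\int_0^rT(\xi',v(t),\xi',v(t))\,dt+O(|v|^3).
\]
Define $g$ near $p$ by $g(\exp_pv)=\psi(\exp_xv(r))-\ell(v)$. If $\exp_pv\in\mathcal S$, then $d(\exp_xv(r))\leq\ell(v)$. So $g\leq0$ on $\mathcal S$ near $p$, while $g(p)=0$ and $\overline\nabla g(p)=\xi'(0)$. By the maximum principle, the trace of $\overline\nabla^2\psi$ on $\xi'(r)^\perp$ is at most $\rho r$. This proves \eqref{lap-d}.

Now choose smooth functions $f_k\geq0$, supported in $\{d>s/2\}$, such that $f_k\to\mathbf 1_E$ in $L^1$ and $\int|\overline\nabla f_k|\to P(E)$. Let $\chi:\R\to[0,1]$ be smooth and nondecreasing. Test \eqref{lap-d} against $f_k(1-\chi(d))$. As $|\overline\nabla d|=1$ almost everywhere on $\{d>0\}$, we obtain
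\[
\int_Mf_k\chi'(d)\leq\int_M(1-\chi(d))|\overline\nabla f_k|+\rho\int_Md\,(1-\chi(d))f_k .
\]
Hence
\[
\int_M\big|\overline\nabla(\chi(d)f_k)\big|\leq\int_M|\overline\nabla f_k|+\rho\int_Md\,(1-\chi(d))f_k .
\]
Let $k\to\infty$ and then $\chi\to\mathbf 1_{(t,\infty)}$. Lower semicontinuity of the total variation gives \eqref{cut}.
\end{proof}

\noindent{\it Proof of Theorem \ref{thm-area}.} (i) Suppose that two such supports are disjoint, and let $d_1,d_2$ be the distances to them. Fix $r>0$ so that $\{d_1\leq r\}$ and $\{d_2\leq r\}$ are disjoint. Choose a smooth $\zeta:M\to[-1,1]$ equal to $-1$ on the first set and to $1$ on the second. Take $c>0$ so small that $h=c\zeta$ satisfies the hypotheses of Lemma \ref{lem-bubble}. Then take $0<s<t\leq r$ with $\rho t<c$.

Let $E$ minimize $P(E)+\int_Eh$ among the sets that contain $\{d_1<s\}$ and are disjoint from $\{d_2<s\}$. By \eqref{cut}, replacing $E$ with $E\cap\{d_2>t\}$ lowers the functional by at least $(c-\rho t)\,|E\cap\{d_2\leq t\}|$. So $E$ is disjoint from $\{d_2\leq t\}$ up to a null set. The same argument for $M\setminus E$ shows that $E$ contains $\{d_1\leq t\}$ up to a null set. Thus the constraints are inactive near $\partial E$. This contradicts Lemma \ref{lem-bubble}.

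(ii) Let $\mathbf M$ be the mass of the varifold and $d$ the distance to its support. By the monotonicity formula, for small $t$ each ball of radius $t$ centered on the support carries mass at least $\frac12\omega_nt^n$, where $\omega_n$ is the volume of the unit ball in $\R^n$. Take a maximal disjoint family of such balls. The concentric balls of radius $3t$ cover $\{d\leq t\}$. So there is a constant $C_n$, depending only on $n$, such that
\begin{equation}\label{tube}
|\{d\leq t\}|\leq C_n\mathbf Mt\qquad\text{for all small }t .
\end{equation}
We claim that $C_n\mathbf M\geq c_0V/4$.

If not, choose $c\in(0,c_0]$ with $C_n\mathbf M+cV<c_0V/4$. Fix $t$ so small that \eqref{tube} holds, $\rho t<c$ and $|\{d\leq t\}|<V/2$. By the coarea formula there is $s\in(0,t)$ with $P(\{d>s\})\leq C_n\mathbf M$. Let $E$ minimize $\mathcal F(E)=P(E)+c|E|$ among the sets $E\subset\{d>s\}$ with $|E|\geq V/2$. Comparison with $\{d>s\}$ shows that $\mathcal F(E)<c_0V/4$. For $t'\in[s,t]$, Lemma \ref{lem-cut} gives
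\begin{equation}\label{lower}
\mathcal F(E_{t'})\leq\mathcal F(E)-(c-\rho t)\,|E\setminus E_{t'}|<\frac{c_0V}4 .
\end{equation}
By Lemma \ref{lem-iso}, $|E_{t'}|\neq V/2$. This volume depends continuously on $t'$, and $E_s=E$. So it exceeds $V/2$ on all of $[s,t]$.

Hence $E_t$ is a competitor, and \eqref{lower} forces $E=E_t$ up to a null set. Thus $E\subset\{d>t\}$ and $V/2<|E|<V$, so neither constraint is active. This contradicts Lemma \ref{lem-bubble} with $h=c$. The claim follows, and (ii) holds with $c(X)=c_0/(4C_n)$. \qed

\begin{thebibliography}{99}

\bibitem{BP} C. Bavard and P. Pansu, \emph{Sur le volume minimal de $\R^2$}, Ann. Sci. \'Ecole Norm. Sup. \textbf{19} (1986), 479--490.

\bibitem{Bo} A. Borel, \emph{Compact Clifford-Klein forms of symmetric spaces}, Topology \textbf{2} (1963), 111--122.

\bibitem{Bu} P. Buser, \emph{A note on the isoperimetric constant}, Ann. Sci. \'Ecole Norm. Sup. \textbf{15} (1982), 213--230.

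\bibitem{CMZ} X. Cheng, T. Mejia and D. Zhou, \emph{Simons' type equation for $f$-minimal hypersurfaces and applications}, arXiv preprint, 2013.

\bibitem{Co} K. Corlette, \emph{Archimedean superrigidity and hyperbolic geometry}, Ann. of Math. \textbf{135} (1992), 165--182.

\bibitem{FL} M. Fr\c{a}czyk and B. Lowe, \emph{Minimal submanifolds and waists of locally symmetric spaces}, arXiv preprint, 2024.

\bibitem{Fr} T. Frankel, \emph{On the fundamental group of a compact minimal submanifold}, Ann. of Math. \textbf{83} (1966), 68--73.

\bibitem{Gr} M. Gromov, \emph{Four lectures on scalar curvature}, in: Perspectives in Scalar Curvature, Vol. 1, World Scientific, 2023.

\bibitem{He} S. Helgason, \emph{Differential Geometry, Lie Groups, and Symmetric Spaces}, Academic Press, 1978.

\bibitem{KM} J. Kahn and V. Markovic, \emph{Immersing almost geodesic surfaces in a closed hyperbolic three manifold}, Ann. of Math. \textbf{175} (2012), 1127--1190.

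\bibitem{KN} S. Kaneyuki and T. Nagano, \emph{On certain quadratic forms related to symmetric Riemannian spaces}, Osaka Math. J. \textbf{14} (1962), 241--252.

\bibitem{Ka1} D. Kazhdan, \emph{Connection of the dual space of a group with the structure of its closed subgroups}, Funct. Anal. Appl. \textbf{1} (1967), 63--65.

\bibitem{Ka2} D. Kazhdan, \emph{Some applications of the Weil representation}, J. Analyse Math. \textbf{32} (1977), 235--248.

\bibitem{Ko} B. Kostant, \emph{On the existence and irreducibility of certain series of representations}, Bull. Amer. Math. Soc. \textbf{75} (1969), 627--642.

\bibitem{Mag} F. Maggi, \emph{Sets of Finite Perimeter and Geometric Variational Problems}, Cambridge University Press, 2012.

\bibitem{MN} F. C. Marques and A. Neves, \emph{Existence of infinitely many minimal hypersurfaces in positive Ricci curvature}, Invent. Math. \textbf{209} (2017), 577--616.

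\bibitem{Ma} Y. Matsushima, \emph{On the first Betti number of compact quotient spaces of higher-dimensional symmetric spaces}, Ann. of Math. \textbf{75} (1962), 312--330.

\bibitem{Mi} J. Millson, \emph{On the first Betti number of a constant negatively curved manifold}, Ann. of Math. \textbf{104} (1976), 235--247.

\bibitem{MSY} N. Mok, Y.-T. Siu and S.-K. Yeung, \emph{Geometric superrigidity}, Invent. Math. \textbf{113} (1993), 57--83.

\bibitem{Mo} F. Morgan, \emph{Regularity of isoperimetric hypersurfaces in Riemannian manifolds}, Trans. Amer. Math. Soc. \textbf{355} (2003), 5041--5052.

\bibitem{SS} R. Schoen and L. Simon, \emph{Regularity of stable minimal hypersurfaces}, Comm. Pure Appl. Math. \textbf{34} (1981), 741--797.

\bibitem{SY} R. Schoen and S.-T. Yau, \emph{Existence of incompressible minimal surfaces and the topology of three dimensional manifolds with non-negative scalar curvature}, Ann. of Math. \textbf{110} (1979), 127--142.

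\bibitem{S} J. Simons, \emph{Minimal varieties in Riemannian manifolds}, Ann. of Math. \textbf{88} (1968), 62--105.

\bibitem{W} B. White, \emph{The maximum principle for minimal varieties of arbitrary codimension}, Comm. Anal. Geom. \textbf{18} (2010), 421--432.

\bibitem{Y} K. Yano, \emph{On harmonic and Killing vector fields}, Ann. of Math. \textbf{55} (1952), 38--45.

\end{thebibliography}

\end{document}
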